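\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mthm}{Main Theorem}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\calH}{\mathcal H}
\newcommand{\calM}{\mathcal M}
\newcommand{\calT}{\mathcal T}
\newcommand{\calK}{\mathcal K}
\newcommand{\calS}{\mathcal S}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tors}{\operatorname{tors}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Homology growth of the strata of differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

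\begin{abstract}
We determine the growth of homology, in every degree and over every field, for every stratum of $k$-differentials, along residual towers of covers pulled back from the moduli space of curves. Betti numbers can grow linearly only in the middle degree, where the rate is the absolute value of the Euler characteristic. Torsion grows subexponentially in all degrees. The same holds for all $\mathrm{GL}^+(2,\RR)$-orbit closures. The proof gives explicit bounds for each cover. It uses Teichm\"uller deformations to retract the classifying space of the framed mapping class group onto a stratum, modulo the end of the stratum.
\end{abstract}
\maketitle

\section{Introduction}

Fix integers $g\ge0$ and $k,n\ge 1$ with $2g-2+n>0$, and a tuple of integers $\mu=(m_1,\dots,m_n)$ with sum $k(2g-2)$. The \emph{stratum} $\calH^k_g(\mu)\subset\calM_{g,n}$ consists of the pointed curves $(C,z_1,\dots,z_n)$ for which $\sum m_iz_i$ is the divisor of a meromorphic $k$-differential. It is a smooth closed substack. Its components have dimension $2g-3+n$, except for those made of $k$-th powers of holomorphic $1$-forms, which have dimension $2g-2+n$ \cite{Sc}.

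Kontsevich and Zorich \cite{KZ} found the connected components of the strata of holomorphic $1$-forms, and Boissy \cite{Bo} showed that each has one end. Dozier and Grushevsky, with Lee \cite{DGL}, counted the ends for meromorphic $1$-forms (see also \cite{Ch2}), and proposed using the boundary to study the higher homology of strata. At present one knows the orbifold Euler characteristics \cite{CMZ,CGMSS}, the cohomology in a stable range for strata with many simple zeros \cite{To,CL}, and some explicit nonzero classes \cite{DG}. Strata need not be aspherical \cite{CHQY}, so their homology is not simply that of their fundamental groups. We refer to \cite{CY} for a survey.

In this paper we determine the homology in all degrees, to leading order in finite covers. Let $\Sigma$ be the closed surface of genus $g$ with $n$ marked points, and let $\calT$ be its Teichm\"uller space. Let $G$ be the subgroup of the pure mapping class group acting trivially on $H_1(\Sigma;\ZZ/3)$. Then $M=\calT/G$ is a smooth quasi-projective variety, finite over $\calM_{g,n}$. Throughout, $Y$ denotes a connected component of one of the following:
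\begin{itemize}
\item the preimage in $M$ of a stratum $\calH_g^k(\mu)$;
\item the normalization of the preimage in $M$ of a projectivized $\mathrm{GL}^+(2,\RR)$-orbit closure of holomorphic $1$-forms.
\end{itemize}
In both cases $Y$ is smooth, quasi-projective and finite over $M$; for orbit closures this follows from \cite{EMM,Fi}. Put $d=\dim_\CC Y$, and assume $d\ge1$. A subgroup $\Lambda\subset G$ of finite index $D$ gives a cover $Y_\Lambda=Y\times_M(\calT/\Lambda)$ of degree $D$. A \emph{multitwist} is a product of powers of Dehn twists about disjoint curves.

\begin{mthm}
For each $Y$ there are a constant $K$ and nontrivial multitwists $\tau_1,\dots,\tau_s\in G$ with the following property. Let $\Lambda\subset G$ have finite index $D$, and let $c$ be the largest number of cycles of any $\tau_a$ on $\Lambda\backslash G$. Then, for every field $\FF$,
\begin{align*}
\dim H_j(Y_\Lambda;\FF)&\le Kc &&\text{for } j\ne d,\\
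\bigl|\dim H_d(Y_\Lambda;\FF)-(-1)^d\chi(Y)\,D\bigr|&\le Kc,\\
\log|\tors H_j(Y_\Lambda;\ZZ)|&\le Kc\log(2D/c)&&\text{for all } j.
\end{align*}
\end{mthm}

If $\Lambda$ is normal, then $D/c$ is the least order of any $\tau_a$ in $G/\Lambda$. This gives the following.

\begin{cor}\label{cor}
Let $\Lambda_1\supset\Lambda_2\supset\cdots$ be any chain of finite-index normal subgroups of $G$ with trivial intersection. Then for every field $\FF$ and every $j$,
\[
\lim_{i\to\infty}\frac{\dim H_j(Y_{\Lambda_i};\FF)}{[G:\Lambda_i]}=
\begin{cases}|\chi(Y)|&j=d,\\0&j\ne d,\end{cases}
\qquad
\lim_{i\to\infty}\frac{\log|\tors H_j(Y_{\Lambda_i};\ZZ)|}{[G:\Lambda_i]}=0.
\]
\end{cor}

By L\"uck's approximation theorem \cite{Lu}, the $L^2$-Betti numbers of the cover $Y\times_M\calT$ vanish outside degree $d$.

\begin{rem}
We compare this with earlier results.
\begin{itemize}
\item For $\calM_{g,n}$ itself, the $L^2$-Betti numbers are concentrated in the middle degree by Gromov \cite{Gr} and McMullen \cite{Mc}. That analytic method does not control torsion or coefficients in $\FF_p$. The distinction is real: mod $p$ growth can exceed rational growth even for closed aspherical manifolds \cite{AOS}.
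\item The closest earlier work is that of Abert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG}. They prove that mod $p$ and torsion growth vanish for mapping class groups in a range of degrees set by Harer's theorem on the curve complex. In large genus this range ends near $2g+n$, well short of the middle degree $3g-3+n$. We show that a stratum inherits such a range, and that for a stratum it reaches the middle.
\item When $Y$ is affine, the theorem follows from the Andreotti--Frankel theorem \cite{AF} and Lemma~\ref{lm:criterion} below. Our proof does not use affineness of any stratum.
\end{itemize}
\end{rem}

The end of $Y$ is a union of circle bundles. The circles become long in deep covers, so the end carries very little homology. It remains to compare $Y$ with its end below the middle degree. For holomorphic $1$-forms this can be done by Morse theory, using the real structure of period coordinates.

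For $k\ge3$ there is no such real structure, and we work outside the stratum. A differential determines a framed mapping class group $\Gamma$, and $Y$ embeds in the infinite cover $X=\calT/\Gamma$ of $M$. We construct a function on $X$, vanishing on $Y$, that decays exponentially along a complete vector field. This retracts each compact part of $X$ onto $Y$, modulo the end of $Y$. On the other hand, below degree $2g-3+n$ the space $X$ can be built out of circles, one multitwist for each multicurve that disconnects $\Sigma$.

\begin{rem}
The error term $Kc$ is part of our method. For general strata we do not prove that $H_j(Y)$ vanishes for $j>d$, and we do not determine the homotopy type of the boundary complex considered in \cite{DGL}.
\end{rem}

\section{Homology growth for strata of holomorphic 1-forms}

We treat orbit closures, and hence the holomorphic strata, first. The first two lemmas hold for every $Y$ and will be used again in Section~\ref{sec:general}.

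Let $\Gamma\subset G$ be a subgroup containing the image of $\pi_1(Y)$; in this section one may take $\Gamma=G$. A \emph{finite complex} is a bounded chain complex of finitely generated free left $\ZZ\Gamma$-modules with chosen bases. For a finite right $\Gamma$-set $\Omega$, put $C_\Omega=\ZZ[\Omega]\otimes_{\ZZ\Gamma}C$. We measure integer matrices by the $\ell^1$ operator norm. A fixed map of finite complexes has norm bounded independently of $\Omega$. The following is an algebraic variant of the cheap rebuilding property of \cite{ABFG}.

\begin{df}\label{df}
A finite complex $C$ is \emph{negligible in degree $j$} if there are a constant $K$ and finitely many nontrivial multitwists $\tau_a\in\Gamma$ such that the following holds. Suppose $0<c\le|\Omega|$ and each $\tau_a$ has at most $c$ cycles on $\Omega$. Then there is a map $h$ of degree one on $C_\Omega$ with $\|h\|\le K(|\Omega|/c)^K$, such that
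\[
e=1-\partial h-h\partial
\]
has rank at most $Kc$ in degree $j$. We use the same term for any complex chain homotopy equivalent to such a $C$.
\end{df}

A \emph{block} is a complex $\ZZ\Gamma\xrightarrow{\ \cdot(\tau-1)\ }\ZZ\Gamma$, placed in any two consecutive degrees, where some power of $\tau\in\Gamma$ is a nontrivial multitwist. The next proposition is proved in the appendix.

\begin{prop}\label{prop:alg}
For bounded below complexes of free $\ZZ\Gamma$-modules:
\begin{enumerate}
\item Blocks are negligible in all degrees.
\item A finite complex with $H_i(C)=0$ for all $i\le j$ is negligible in degree $j$.
\item If the identity of a finite complex $C$ factors, up to homotopy, through a complex negligible in degree $j$, then $C$ is negligible in degree $j$.
\item If $0\to C'\to C\to C''\to0$ is exact and $C',C''$ are negligible in degree $j$, then so is $C$.
\item If $C$ is negligible in degree $j$, there is a constant $K'$ such that, for all $\Omega,c$ as in Definition~\ref{df} and every field $\FF$,
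\[
\dim H_j(C_\Omega\otimes\FF)\le K'c,\qquad \log|\tors H_j(C_\Omega)|\le K'c\log(2|\Omega|/c).
\]
\end{enumerate}
\end{prop}

Choose a smooth projective compactification of $Y$ with simple normal crossing boundary. Its real oriented blow-up $\widehat Y$ along the boundary is a compact manifold with corners, with interior $Y$. We write $\partial Y$ for its boundary. Let $C(Y)$, $C(\partial Y)$ and $C(Y,\partial Y)$ be the chain complexes of $\widehat Y$, of $\partial Y$ and of the pair, with coefficients in $\ZZ\Gamma$. We replace them by homotopy equivalent finite complexes when convenient. For $\Omega=\Lambda\backslash G$ they compute the corresponding homology groups of $Y_\Lambda$.

\begin{lm}\label{lm:end}
The complex $C(\partial Y)$ is negligible in all degrees.
\end{lm}
\begin{proof}
The map $Y\to M$ is proper. So a small punctured disc transverse to a boundary divisor gives a family of pointed curves with singular stable limit. By stable reduction, some power of its monodromy is a nontrivial multitwist.

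Each closed boundary face of $\widehat Y$ is a circle bundle over a compact manifold with corners, whose fiber is a meridian of a boundary divisor. Filter the base by cells. The chain complex of the face is then filtered with quotients homotopy equivalent to blocks. It is negligible in all degrees by Proposition~\ref{prop:alg}(1),(4). Intersections of closed faces are disjoint unions of closed faces, so Mayer--Vietoris and (4) finish the proof.
\end{proof}

\begin{lm}\label{lm:criterion}
If $C(Y)$ or $C(Y,\partial Y)$ is negligible in all degrees $j<d$, then the Main Theorem holds for $Y$.
\end{lm}
\begin{proof}
By Lemma~\ref{lm:end} and Proposition~\ref{prop:alg}(4), both complexes are negligible in degrees $j<d$. Collect all the multitwists involved into one list. Part (5) gives the required bounds in degrees $j<d$, for $Y_\Lambda$ and for the pair $(Y_\Lambda,\partial Y_\Lambda)$. Poincar\'e--Lefschetz duality and universal coefficients give
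\begin{align*}
\dim H_j(Y_\Lambda;\FF)&=\dim H_{2d-j}(Y_\Lambda,\partial Y_\Lambda;\FF),\\
\tors H_j(Y_\Lambda;\ZZ)&\cong\tors H_{2d-j-1}(Y_\Lambda,\partial Y_\Lambda;\ZZ).
\end{align*}
This bounds the Betti numbers for $j>d$ and the torsion for $j\ge d$. The estimate for the middle Betti number follows from $\chi(Y_\Lambda)=D\chi(Y)$.
\end{proof}

\begin{thm}\label{thm:hol}
The Main Theorem holds for orbit closures, and in particular for strata of holomorphic $1$-forms.
\end{thm}

The proof follows the pattern of \cite{AF}. Exhaustion functions built from the area and the short saddle connections were used by Mondello \cite{Mo}, who estimated their Levi forms. We need the real Hessian.

\begin{proof}
Let $L\to Y$ be the $\CC^*$-bundle of nonzero forms $\omega$, and put $N=d+1=\dim_\CC L$. By \cite{EMM}, period coordinates identify $L$ locally with an open subset of $V_\CC=V\otimes\CC$, for a real subspace $V$ of relative cohomology. All Hessians are taken in these coordinates. The period $z_\gamma$ of a saddle connection $\gamma$ is a linear form on $V_\CC$ that is real on $V$. The area $A$ is a Hermitian form with $A(\bar v)=-A(v)$. Let $\ell$ be the length of the shortest saddle connection.

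The space $L$ is the complement of the zero section in the tautological line bundle $\eta$. On the stratum $\kappa_1=(2g-2+n)\eta$, because the log canonical bundle of the universal curve is $\eta(\sum(m_i+1)z_i)$ and is trivial along the sections (see \cite{Ch1}). The class $\kappa_1$ is ample on $\overline\calM_{g,n}$ \cite{Co}. Hence $\eta$ is ample on $Y$ and has a smooth norm of positive curvature. The Levi form of $\Psi(\omega)=-\log\|\omega\|^2$ is then semipositive, with kernel exactly $\CC\omega$.

Fix $R>0$ and consider the compact set $\calK=\{A\le R+2,\ \ell\ge0.9\}\subset L$. Near $\calK$, a saddle connection of length at most $1.3$ is too short to break into two. So each point of $\calK$ has a coordinate neighborhood with a finite set $\calS$ of saddle connections that persist throughout the neighborhood and include all those of length at most $1.3$. Call $W\subset V_\CC$ \emph{admissible} if it is the common kernel of a set, possibly empty, of the forms $z_\gamma$ with $\gamma\in\calS$.

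\begin{claim}\label{cl:1}
There are a finite cover of $\calK$ by such neighborhoods and an $\varepsilon>0$, with $\varepsilon|\Psi|\le\frac12$ on $\calK$, such that the following holds. At each point of each neighborhood, and for each admissible $W$, the form $\Hess(A+\varepsilon\Psi)$ is positive definite on a real subspace of $W$ of dimension $\dim_\CC W$.
\end{claim}

Fix $\omega\in\calK$ and $W$, and let $W_0$ be the radical of $A|_W$. Conjugation preserves $W$ and reverses the sign of $A$. So $A$ is positive definite on a real subspace $P_1\subset W$ of dimension $\dim_\CC(W/W_0)$.

Since $A(\omega)>0$, we have $\omega\notin W_0$, and the Levi form of $\Psi$ is positive definite on $W_0$. A real subspace $E\subset W_0$ on which $\Hess\Psi\le0$ therefore satisfies $E\cap iE=0$. Hence $\Hess\Psi$ is positive definite on a real subspace $P_0\subset W_0$ of dimension $\dim_\CC W_0$.

On $P_1\oplus P_0$, the form $\Hess(A+\varepsilon\Psi)$ has positive diagonal blocks of orders $1$ and $\varepsilon$, and off-diagonal blocks of order $\varepsilon$. It is thus positive definite for all small $\varepsilon$, uniformly near $\omega$. There are finitely many $W$ near $\omega$, so Claim~\ref{cl:1} follows by compactness.

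Choose a smooth $\rho\colon\RR\to[0,1]$ equal to $1$ up to $1.1$ and to $0$ beyond $1.2$. Near $\calK$, define the smooth function
\[
\Phi_p=A+\varepsilon\Psi+\frac1p\sum_\gamma\rho(|z_\gamma|)\,|z_\gamma|^{-p},
\]
where the sum runs over all saddle connections.

\begin{claim}\label{cl:2}
For large $p$, the form $\Hess\Phi_p$ has at least $N$ positive eigenvalues at every point of $\calK$.
\end{claim}

Otherwise there are counterexamples $\omega_p\to\omega$ with $p\to\infty$. Work in one of our neighborhoods containing $\omega$, and put $\lambda_\gamma=|z_\gamma(\omega_p)|^{-p}$. Pass to a subsequence along which the ordering of the $\lambda_\gamma$ is fixed, and each $p\lambda_\gamma$ either stays bounded or tends to infinity. In the second case call $\gamma$ \emph{active}.

Write $v_\gamma=z_\gamma(v)/z_\gamma(\omega_p)$. Where $|z_\gamma|<1.1$, the term of $\gamma$ has Hessian
\[
\lambda_\gamma\bigl((p+1)(\Re v_\gamma)^2-(\Im v_\gamma)^2\bigr).
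\]
Elsewhere its Hessian is exponentially small in $p$. So the inactive terms contribute at least $-o(1)|v|^2$.

List the active $\gamma$ by decreasing $\lambda_\gamma$, and keep those for which $z_\gamma$ is independent of the earlier forms. Call these $\gamma_1,\dots,\gamma_r$. Each active $z_\gamma$ is a fixed linear combination of forms $z_{\gamma_i}$ with $\lambda_{\gamma_i}\ge\lambda_\gamma$. Let $W$ be their common kernel, let $W'$ be a complex complement, and let $P\subset W$ be the subspace given by Claim~\ref{cl:1} at $\omega$. The real subspace
\[
\{v\in P\oplus W':\ v_{\gamma_1},\dots,v_{\gamma_r}\in\RR\}
\]
has dimension $\dim_\CC W+r=N$. On it, for a constant $C_0$ independent of $p$,
\[
\Hess\Phi_p(v)\ge\Hess_\omega(A+\varepsilon\Psi)(v)+\sum_i(p-C_0)\lambda_{\gamma_i}|v_{\gamma_i}|^2-o(1)|v|^2 .
\]
The first term is positive definite on $P$, and the coefficients in the sum tend to infinity. So the right side is positive definite for large $p$. This contradiction proves Claim~\ref{cl:2}.

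For large $p$ we have $\Phi_p\ge R+\frac32$ on the frontier of $\calK$, while $\Phi_p\le R+\frac12$ on $\{A\le R,\ \ell\ge2\}$. A $C^2$-small perturbation of $\Phi_p$ is a Morse function with all indices at most $N$. Thus $\{A\le R,\ \ell\ge2\}$ lies in a subset of $L$ homotopy equivalent to a complex of dimension at most $N$. Every compact subset of $L$ can be scaled into such a set, for some $R$. It follows that $H_j(L;E)=0$ for all $j>N$ and all local systems $E$.

By the Gysin sequence, $H_j(Y;E)=0$ for $j>d$. By duality, $H^i(Y,\partial Y;E)=0$ for $i<d$. If $E=H_i(C(Y,\partial Y))$ is the first nonzero homology module, then $H^i(Y,\partial Y;E)=\operatorname{Hom}_{\ZZ\Gamma}(E,E)\neq0$, so $i\ge d$. Now apply Proposition~\ref{prop:alg}(2) and Lemma~\ref{lm:criterion}.
\end{proof}

\section{Homology growth for general strata}\label{sec:general}

Now let $Y$ be a stratum component with $d=2g-3+n$. Claim~\ref{cl:1} is no longer available. The area may be infinite, and for $k\ge3$ the periods lie in a twisted cohomology group that conjugation does not preserve. We replace Morse theory by two statements about the framed mapping class group $\Gamma$.
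\begin{itemize}
\item The map $C(Y)\to C(Y,\partial Y)$ extends over every compact part of the classifying space $\calT/\Gamma$ (Proposition~\ref{prop:collapse}).
\item Below degree $d$, the chain complex of $\calT/\Gamma$ is built from blocks (Proposition~\ref{prop:resolution}).
\end{itemize}

We begin with the holonomy map of Veech \cite{Ve}. Write $\Sigma^\circ$ for $\Sigma$ with its marked points removed, and $U\Sigma^\circ$ for its bundle of tangent directions. Each $x=(C,z_1,\dots,z_n)\in\calT$ carries a flat conformal metric on $\Sigma^\circ$ with singularity $|z|^{m_i/k}|dz|$ at $z_i$, unique up to scale. Explicitly, for any nonzero meromorphic $1$-form $\alpha$, it is $e^\varphi|\alpha|$. Here $\varphi$ is a single-valued real function, harmonic off a finite set, and near each point $P$
\begin{equation}\label{eq:phi}
\varphi=(m_P/k-\operatorname{ord}_P\alpha)\log|z|+(\text{harmonic}),
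\end{equation}
with $m_P=0$ at unmarked points. Such a function exists because the coefficients sum to zero.

The Levi-Civita connection form of this metric is closed. Multiplying it by $k/2\pi$ gives a class $w_x\in H^1(U\Sigma^\circ;\RR)$, which depends smoothly and equivariantly on $x$. On the tangent lift $\hat\delta$ of an immersed loop avoiding the singular points,
\begin{equation}\label{eq:w}
w_x(\hat\delta)=k\operatorname{wind}_\alpha(\delta)+\frac{k}{2\pi}\int_\delta *d\varphi ,
\end{equation}
where $\operatorname{wind}_\alpha$ is the winding number relative to the horizontal direction of $\alpha$. The class $w_x$ is integral exactly when there is a nonzero parallel $k$-differential, that is, when $x$ lies over $\calH^k_g(\mu)$.

Choose a component $\widetilde Y$ of the preimage of $Y$ in $\calT$. On it $w_x$ takes a constant integral value $w$. Let $\Gamma\subset G$ be the stabilizer of $w$; compare \cite{CS}. It contains the stabilizer of $\widetilde Y$, so $Y$ lifts to a closed submanifold of
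\[
X=\calT/\Gamma .
\]
All the classes $w_x$ agree on the circle fiber and on small loops around the marked points. Therefore
\[
\beta(x)=w_x-w
\]
lies in $H^1(\Sigma;\RR)$. Let $\|\cdot\|_x$ be the Hodge norm, and put
\[
u(x)=\|\beta(x)\|_x^2 .
\]
This is a smooth $\Gamma$-invariant function, so it descends to $X$. It vanishes on $Y$, and its zero set lies over the stratum. Hence $Y$ is open and closed in $\{u=0\}\subset X$.

A fixed class $[\Re\alpha]$ contracts at the maximal rate along the Teichm\"uller geodesic of $\alpha$ (see \cite{Fo}). The class $\beta(x)$ is not fixed, but we now show that its variation does not affect this rate.

\begin{lm}\label{lm:contract}
If $u(x)>0$, there is a tangent vector $v$ at $x$, of Teichm\"uller norm at most $1$, with $du(v)=-2u(x)$.
\end{lm}
\begin{proof}
Let $\alpha$ be the holomorphic $1$-form on $C$ with $[\Re\alpha]=\beta(x)$. The forms
\[
\alpha_t=e^t\Re\alpha+ie^{-t}\Im\alpha,
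\]
with the marked points unchanged, define a smooth path $x_t$ in $\calT$ of speed at most $1$. Let $*_t$ be the Hodge star of $x_t$, and write its flat metric as $e^{\varphi_t}|\alpha_t|$. The horizontal direction of $\alpha_t$ does not depend on $t$. By \eqref{eq:w}, the class $\frac{2\pi}k(\beta(x_t)-\beta(x))$ is represented by
\[
\theta_t=*_t\,d\varphi_t-*_0\,d\varphi_0
\]
on the complement of the finite set $Z$ of marked points and zeros of $\alpha$.

By \eqref{eq:phi}, $\theta_t$ has period zero around each point of $Z$. If $r$ denotes the $|\alpha|$-distance to that point, then $\theta_t=O(1/r)$, so locally $\theta_t=d\psi$ with $\psi=O(\log\frac1r)$. Subtracting the differential of a cutoff of $\psi$ makes $\theta_t$ vanish near the point. This does not change $\int\theta_t\wedge\Im\alpha$, since the boundary terms in Stokes' theorem are $O(r\log\frac1r)$. So this integral computes the cup product of $[\theta_t]$ with $[\Im\alpha]$.

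We have $*_t\Im\alpha=-e^{2t}\Re\alpha$. Since $\varphi_t$ is single-valued and $O(\log\frac1r)$, Stokes' theorem gives, for every $t$,
\[
\int *_t\,d\varphi_t\wedge\Im\alpha=e^{2t}\int d\varphi_t\wedge\Re\alpha=0 .
\]
Thus $\beta(x_t)-\beta(x)$ has zero cup product with $[\Im\alpha]=*_0\beta(x)$. In other words, it is orthogonal to $\beta(x)$ for the Hodge inner product at $x$. Finally $\beta(x)=e^{-t}[\Re\alpha_t]$, and the area of $\alpha_t$ is constant. Therefore
\[
\frac d{dt}\Big|_{t=0}u(x_t)=\frac d{dt}\Big|_{t=0}\|\beta(x)\|^2_{x_t}=\frac d{dt}\Big|_{t=0}e^{-2t}u(x)=-2u(x).\qedhere
\]
\end{proof}

Let $Y_0\subset Y$ be the complement of an open collar of $\partial Y$. It is compact and homotopy equivalent to $Y$. For a subset $S\subset X$, let $C(S)$ be the singular chain complex of its preimage in $\calT$.

\begin{prop}\label{prop:collapse}
For every compact set $S\subset X$ containing $Y_0$, the natural map $C(Y_0)\to C(Y,\partial Y)$ factors, up to homotopy, through $C(Y_0)\to C(S)$.
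\end{prop}
\begin{proof}
Choose a closed normal disc bundle $\pi\colon B\to Y_0$ in $X$, thin enough that $B\cap\{u=0\}=Y_0$. Its sphere bundle is compact, so $u\ge\varepsilon$ there for some $\varepsilon>0$. Put $U=\{u<\varepsilon\}$.

We first move $S$ into $U$. The conditions $\|v\|<2$ and $du(v)<-u$ on a tangent vector are open and convex. By Lemma~\ref{lm:contract} and a partition of unity, some smooth vector field on $\{u>0\}$ satisfies both. Multiply it by a cutoff function of $u$ that vanishes for $u\le\varepsilon/4$ and equals $1$ for $u\ge\varepsilon/2$. The result is a bounded vector field on $X$. It is complete, because the Teichm\"uller metric is complete. Its flow fixes $Y$, and $u$ decays exponentially along it while $u\ge\varepsilon/2$. Flowing for a long enough time gives a map $S\to U$ that is the identity on $Y_0$.

Next we collapse $U$. Let $Y_1\subset\operatorname{int}Y_0$ be the complement of a larger collar, and let $B^\circ$ be the interior of $B$. The set $F=U\cap\pi^{-1}(Y_1)$ is closed in $U$. It lies in the open set $U'=U\cap B^\circ$, since $U$ misses the sphere bundle. Excision and $\pi$ give
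\begin{multline*}
C(U)\to C(U,U\setminus F)\simeq C(U',U'\setminus F)\\
\longrightarrow C(\operatorname{int}Y_0,\operatorname{int}Y_0\setminus Y_1)\simeq C(Y,\partial Y).
\end{multline*}
On $Y_0$ this is the natural map, up to homotopy. Compose it with $C(S)\to C(U)$.
\end{proof}

We turn to the group $\Gamma$. By a \emph{multicurve} we mean a simplex of the curve complex of $\Sigma^\circ$. It is \emph{disconnecting} if its complement is disconnected.

\begin{lm}\label{lm:twist}
Every disconnecting multicurve supports a nontrivial multitwist in $\Gamma$.
\end{lm}
\begin{proof}
Let $\gamma_1,\dots,\gamma_r$ be its curves, with arbitrary orientations. Winding numbers are twist-linear \cite{HJ}: the twist about $\gamma$ changes $w(\hat\delta)$ by $\langle\delta,\gamma\rangle\,w(\hat\gamma)$. So $\prod T_{\gamma_i}^{a_i}$ fixes $w$ whenever
\[
\sum_i a_i\,w(\hat\gamma_i)\,[\gamma_i]=0\quad\text{in }H_1(\Sigma;\ZZ).
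\]
The classes $[\gamma_i]$ are linearly dependent, because the multicurve disconnects. Hence the vectors $w(\hat\gamma_i)[\gamma_i]$ are also dependent, and there is a nonzero integer solution $(a_i)$. Multiplying it by $3$ puts the multitwist in $G$.
\end{proof}

\begin{lm}\label{lm:conn}
Let $\Delta$ be the order complex of the poset of disconnecting multicurves. Then $\widetilde H_j(\Delta;\ZZ)=0$ for $j\le d-2$.
\end{lm}
\begin{proof}
By Harer \cite{Ha}, the curve complex of a surface of genus $g'$ with $n'\ge1$ punctures is $(2g'-5+n')$-connected. So the poset $P$ of all multicurves is $(d-2)$-connected.

Build $P$ from the poset of disconnecting multicurves by adding the remaining multicurves in decreasing order of their number of curves. Suppose $\sigma$ is added, and has $r$ curves. At that moment all larger multicurves are present and no smaller one is. So adding $\sigma$ cones off the barycentric subdivision of the curve complex of $\Sigma^\circ\setminus\sigma$. This surface is connected, of genus $g-r$, with $n+2r$ punctures. Its curve complex is again $(d-2)$-connected. Hence $H_j(P,\Delta)=0$ for $j\le d-1$, and the lemma follows.
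\end{proof}

\begin{prop}\label{prop:resolution}
The trivial module $\ZZ$ has a free $\ZZ\Gamma$-resolution in which every finite set of elements lies in a finite subcomplex that is negligible in all degrees $j<d$.
\end{prop}
\begin{proof}
We use a standard construction of Wall \cite{Wa} (see \cite[Lemma~1.5]{Br}). Let $M_*$ be a complex of modules in degrees $\ge0$, and let $F_{p,*}$ be a free resolution of $M_p$ for each $p$. Then $M_*$ is quasi-isomorphic to a free complex $\bigoplus F_{p,q}$, filtered by $p$, whose successive quotients are the $F_{p,*}$ shifted by $p$.

Call a module \emph{good} if it has a free resolution with a well-ordered filtration whose successive quotients are blocks. Direct sums of good modules are good. By Wall's construction, so is any module with a resolution by good modules.

Suppose $S'\lhd S\subset\Gamma$ and $\ZZ[\Gamma/S']$ is good. Take a free resolution of $\ZZ$ over $\ZZ[S/S']$ and induce it from $S$ to $\Gamma$. This resolves $\ZZ[\Gamma/S]$ by sums of copies of $\ZZ[\Gamma/S']$, so $\ZZ[\Gamma/S]$ is good.

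Now let $S\subset\Gamma$ be the stabilizer of a simplex $\sigma_0\subsetneq\dots\subsetneq\sigma_q$ of $\Delta$. The multitwists in $\Gamma$ supported on $\sigma_0$ form an abelian normal subgroup $S'\lhd S$. By Lemma~\ref{lm:twist} it contains some $\tau\ne1$. The module $\ZZ[\Gamma/\langle\tau\rangle]$ is resolved by one block. Applying the previous paragraph twice, to $\langle\tau\rangle\lhd S'\lhd S$, shows that $\ZZ[\Gamma/S]$ is good. Thus all the simplicial chain modules $C_q(\Delta)$ are good.

By Lemma~\ref{lm:conn}, the sequence
\[
C_{d-1}(\Delta)\to\dots\to C_0(\Delta)\to\ZZ\to0
\]
is exact. Extend it to a resolution of $\ZZ$ using free modules in degrees $\ge d$, and apply Wall's construction once more. We obtain a free resolution with a well-ordered filtration, in which each quotient is either a block or a single copy of $\ZZ\Gamma$ in a degree $\ge d$.

The boundary of each piece involves only itself and finitely many earlier pieces. By transfinite induction, every finite set of pieces lies in a subcomplex made of finitely many pieces. Such a subcomplex is negligible in degrees $j<d$, by Proposition~\ref{prop:alg}(1),(2),(4).
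\end{proof}

\begin{proof}[Proof of Main Theorem]
There are two cases.

\medskip
\underline{Case 1.} $Y$ comes from an orbit closure, or consists of $k$-th powers of holomorphic $1$-forms. In the latter situation $Y$ is, as a subvariety of $M$, a component of a stratum of holomorphic $1$-forms. So Theorem~\ref{thm:hol} applies.

\medskip
\underline{Case 2.} $Y$ is any other stratum component, so that $d=2g-3+n$. Since $\calT$ is contractible and $\Gamma$ acts freely, $C(X)$ is a free resolution of $\ZZ$. It is therefore homotopy equivalent to the resolution $F$ of Proposition~\ref{prop:resolution}.

Take a finite model for $C(Y)\simeq C(Y_0)$. The map $C(Y)\to C(X)\simeq F$ lands in a finite subcomplex $F_0$ that is negligible in degrees $j<d$. Write $a\colon C(Y)\to F_0$ for the resulting map. The composite
\[
C(Y)\xrightarrow{a}F_0\to C(X)
\]
is homotopic to the map induced by $Y_0\subset X$. By finite generation, the map $F_0\to C(X)$ and the homotopy both take values in $C(S)$ for some compact $S\supset Y_0$. Proposition~\ref{prop:collapse} then gives $b\colon F_0\to C(Y,\partial Y)$ such that $ba$ is homotopic to the natural map $\iota\colon C(Y)\to C(Y,\partial Y)$.

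Let $Q$ be the homotopy pullback of $b$ and $\iota$, that is, the shifted cone of
\[
(b,-\iota)\colon F_0\oplus C(Y)\to C(Y,\partial Y).
\]
The kernel of $Q\to F_0$ is the shifted cone of $-\iota$, which is homotopy equivalent to $C(\partial Y)$. By Lemma~\ref{lm:end} and Proposition~\ref{prop:alg}(4), $Q$ is negligible in degrees $j<d$.

The maps $a$ and $\mathrm{id}$, together with the homotopy $ba\simeq\iota$, define a map $C(Y)\to Q$. Its composite with the projection $Q\to C(Y)$ is the identity. By Proposition~\ref{prop:alg}(3), $C(Y)$ is negligible in degrees $j<d$. Lemma~\ref{lm:criterion} completes the proof.
\end{proof}

\appendix
\section{Negligible complexes}

Here we prove Proposition~\ref{prop:alg}. Cutting long circles into arcs, as in (1), is the basic step of \cite{ABFG}. The estimate in (5) is a form of Gabber's lemma \cite{So}.

\begin{proof}[Proof of Proposition~\ref{prop:alg}]
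(1) As the list of multitwists, take one power of $\tau$ that is a nontrivial multitwist. Then $\tau$ also has at most $c$ cycles on $\Omega$. Up to a shift, $C_\Omega$ is the cellular chain complex of a union of at most $c$ circles, with $|\Omega|$ vertices in total.

Put $T=\lceil|\Omega|/c\rceil$. Delete at most $|\Omega|/T+c\le2c$ edges, so that what remains is a union of arcs with at most $T$ vertices each. Let $h$ send a vertex to the path that reaches it from the first vertex of its arc, and let $h$ vanish on edges. Then $\|h\|\le T$. The map $e$ sends each vertex to the first vertex of its arc, and kills every edge that was not deleted. So $e$ has rank at most $2c$ in each degree.

(2) The complex is split exact in degrees $\le j$. So there is a $\ZZ\Gamma$-linear $h$ with $e=0$ in degree $j$.

(3) Write $1=ba+\partial s+s\partial$, where $a\colon C\to C'$ and $b\colon C'\to C$, and $C'$ is finite and negligible in degree $j$. If $h'$ and $e'$ are as in the definition for $C'$, take $h=s+bh'a$. Then $e=be'a$.

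(4) Up to homotopy, $C$ is the cone of a map between finite models of $C''[-1]$ and $C'$. So we may assume that all three complexes are finite and that $C=C'\oplus C''$ as a graded module. Use the union of the two lists of multitwists.

Put $h_1=h'\oplus h''$ and $e_1=1-\partial h_1-h_1\partial$. The chain map $e_1$ preserves $C'_\Omega$, and induces $e'$ and $e''$ on the subcomplex and the quotient. In degree $j$, it sends a rational subspace of codimension $\operatorname{rank}e''$ into $C'_\Omega\otimes\QQ$. Hence
\[
\operatorname{rank}e_1^2\le\operatorname{rank}e'+\operatorname{rank}e''
\]
in that degree. Now $e_1^2=1-\partial h-h\partial$ for $h=h_1+h_1e_1$, and $\|h\|$ is bounded by a fixed polynomial in $\|h'\|$ and $\|h''\|$.

(5) The map $e$ induces the identity on $H_j(C_\Omega\otimes\FF)$, and its rank over $\FF$ is at most its rank over $\QQ$. This gives the first bound.

Let $B$ be the group of boundaries in degree $j$, and let $B'$ be its saturation in the group of chains. Then $\tors H_j(C_\Omega)=B'/B$. Elements $x\in B'$ are cycles, so $ex\equiv x\pmod B$. Therefore $e(B')/e(B)$ surjects onto $B'/B$.

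The finite group $e(B')/e(B)$ is a subgroup of the cokernel of the integer matrix $e\,\partial_{j+1}$, whose rank $r$ is at most $Kc$. The order of the torsion of this cokernel is the greatest common divisor of the $r\times r$ minors. By Hadamard's inequality it is at most $\max(1,\|e\,\partial_{j+1}\|)^r$. Since $\|e\,\partial_{j+1}\|$ is bounded by a fixed polynomial in $|\Omega|/c$, the second bound follows.
\end{proof}

\end{document}
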